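\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\PP{{\mathbb P}}
\def\cN{{\mathcal N}}
\def\cY{{\mathcal Y}}
\def\d{{\partial}}
\def\eps{\varepsilon}
\def\la{\lambda}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\begin{document}
\title[Nonlinear Maxwell-Schr\"odinger up to the critical power]{Global well-posedness of the nonlinear Maxwell-Schr\"odinger system in 3D up to the energy-critical power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Maxwell-Schr\"odinger system in $\R^3$ with a defocusing power nonlinearity is globally well-posed, in the energy space and in $H^2\times H^{3/2}$, for every power up to and including the quintic one. There is no size or symmetry restriction, and uniqueness is unconditional. As an application, the Lorentz force of a finite energy solution is integrable locally in time, and the Quantum Magnetohydrodynamic system has global energy-conserving weak solutions at this regularity.
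\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the Cauchy problem in $\R^3$
\begin{equation}\label{eq:ms}
\left\{\begin{aligned}
&i\d_tu=-\tfrac12\Delta_Au+\phi u+|u|^{2(\gamma-1)}u,\\
&\Box A=\PP J(u,A),\qquad \diver A=0,
\end{aligned}\right.\qquad (u,A,\d_tA)(0)=(u_0,A_0,A_1).
\end{equation}
We write $\nabla_A=\nabla-iA$, $\Delta_A=\nabla_A\cdot\nabla_A$, $\phi=(-\Delta)^{-1}|u|^2$ and $J(u,A)=\IM(\bar u\nabla_Au)$, and $\PP$ is the Leray projection. The flow formally preserves the charge $\|u\|_{L^2}^2$ and the energy
\[
\mathcal E=\int\frac12|\nabla_Au|^2+\frac12|\d_tA|^2+\frac12|\nabla A|^2+\frac12|\nabla\phi|^2+\frac1\gamma|u|^{2\gamma}\,dx .
\]
The power is cubic for $\gamma=2$, and it is quintic and energy-critical for $\gamma=3$. We use the phase spaces
\[
X_E=H^1\times H^1\times L^2,\qquad X=H^2\times H^{3/2}\times H^{1/2},
\]
in which the last two components are real and divergence free.

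Without the power term, global finite energy weak solutions were constructed by Guo, Nakamitsu and Strauss \cite{GNS}, and global regular solutions by Nakamura and Wada \cite{NW}. Bejenaru and Tataru \cite{BT} proved global well-posedness in $X_E$ with a wave packet parametrix; their solutions are unique as limits of regular ones.

For \eqref{eq:ms}, Antonelli, D'Amico and Marcati \cite{ADM} proved local well-posedness in $X$ when $\gamma>3/2$, and global existence of weak solutions when $1<\gamma<3$. The best global well-posedness result known to us is due to Antonelli, Marcati and Scandone \cite{AMS1}. In the present notation it covers $1<\gamma\le2$ and data in $H^2\times H^r\times H^{r-1}$, $4/3\le r<3$. In \cite{AMS2} the same authors obtain global weak solutions of the associated Quantum Magnetohydrodynamic (QMHD) system for $\gamma<3$ and data in $H^1\times H^r\times H^{r-1}$, $r>1$. Both papers leave open whether the Lorentz force is defined for solutions that only have finite energy.

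Our two main results cover the whole range $1<\gamma\le 3$. Solutions are always meant in the sense of distributions.

\begin{thm}[Global well-posedness in the energy space]\label{th:1}
Let $1<\gamma\le3$. For every datum in $X_E$, system \eqref{eq:ms} has a unique solution with $(u,A,\d_tA)\in C(\R;X_E)$. Moreover:
\begin{itemize}
\item charge and energy are conserved;
\item the flow map is continuous from $X_E$ to $C([-T,T];X_E)$ for every $T$;
\item $u\in L^q_{loc}(\R;L^\infty)$ for $q<4$, $J\in L^2_{loc}(\R;L^2)$, and $|u|^{2(\gamma-1)}u\in L^1_{loc}(\R;H^1)$;
\item if $\gamma<3$, uniqueness holds in $L^\infty(I;X_E)$ on any interval $I\ni0$.
\end{itemize}
\end{thm}

\begin{thm}[Global well-posedness in $X$]\label{th:2}
Let $1<\gamma\le3$. If the datum is in $X$, then $(u,A,\d_tA)\in C(\R;X)$. The flow map is continuous from $X$ to $C([-T,T];X)$ for every $T$.
\end{thm}

\begin{rem}
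Thus $T_{max}=\infty$ in \cite[Theorem 1.1]{ADM} whenever $\gamma\le3$, and the weak solutions of \cite[Theorem 1.2]{ADM} are unique and regular. The proofs remain valid if the power term is deleted, so finite energy weak solutions of the classical system in the Coulomb gauge are unique too. We make no claim for $\gamma>3$.
\end{rem}

We do not prove loss-free Strichartz estimates for the magnetic flow. Instead we prove the loss-free \emph{bilinear} estimate \eqref{eq:bil}, which is enough to place the quintic term in $L^1H^1$. It comes from the bilinear virial identity of Planchon and Vega \cite{PV}, a form of the interaction Morawetz estimate \cite{CKSTT1}, applied to dyadic pieces inside a bootstrap as in Ifrim and Tataru \cite{IT}. The error in that identity is the Lorentz force. The key point is Lemma \ref{lem:K}, which bounds this force with a power gain, because wave energy moves with speed at most one while a particle of frequency $\la$ moves with speed $\la$. The use of local energy decay to sum short time estimates is taken from \cite{BT}. For the pairing of wave and Schr\"odinger balance laws, see also \cite{HTZ}.

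For $\gamma=3$ we combine Bourgain's induction on energy \cite{B} with the theorem of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT2} on the quintic Schr\"odinger equation. As in Ionescu and Pausader \cite{IP}, an extinction lemma transfers the Euclidean result to our setting.

Section \ref{s:prel} contains notation and estimates for the free flow, and Section \ref{s:lin} the linear magnetic theory. In Section \ref{s:lwp} we solve \eqref{eq:ms} for a time depending only on the $X_E$ norm of the datum. Section \ref{s:glob} proves the two theorems, and Section \ref{s:qmhd} treats the QMHD system. The proposition behind unconditional uniqueness is proved in the Appendix.

\section{Notation and Preliminaries}\label{s:prel}
Set $p=2\gamma-1\in(1,5]$, $N(u)=|u|^{p-1}u$, $\cN(u)=\phi u+N(u)$ and
\[
H_A=-\tfrac12\Delta_A=-\tfrac12\Delta+V_A,\qquad V_A=iA\cdot\nabla+\tfrac12|A|^2 .
\]
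By Hardy's inequality, on bounded sets of $H^1$ the map $u\mapsto\phi u$ is Lipschitz both for the $H^1$ norm and for the $L^2$ norm. We fix $\delta=10^{-3}$. The letter $I$ denotes a compact interval with $|I|\le1$, and $L^qL^r=L^q(I;L^r(\R^3))$.

Frequencies $\la,\mu,\nu$ range over $1,2,4,\dots$. The multiplier $P_{\le\la}$ is a standard radial cutoff, equal to $1$ for $|\xi|\le\la$ and to $0$ for $|\xi|\ge2\la$. We put $P_1=P_{\le1}$, $P_\la=P_{\le\la}-P_{\le\la/2}$, $u_\la=P_\la u$, and define $u_{\le\la}$, $u_{>\la}$ accordingly. After normalization, smooth multipliers localized at one frequency are averages of translations. We use this without comment in estimates that are invariant under separate translations of the factors.

If $(i\d_t+\frac12\Delta)w=g+G$ and $0<\tau\le1$, then
\begin{equation}\label{eq:KT}
\|w\|_{L^2L^6}^2\lesssim\tau^{-1}\|w\|_{L^\infty L^2}^2+\tau\|g\|_{L^2L^2}^2+\|G\|_{L^2L^{6/5}}^2 .
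\end{equation}
Indeed, one applies the endpoint Strichartz estimate \cite{KT} on intervals of length at most $\tau$ and sums the squares, as in \cite{KTz,NW}.

For a smooth solution of $i\d_tw=H_aw+R$, with $J=J(w,a)$, direct computation gives
\begin{align}
&\d_t|w|^2+\diver J=2\IM(\bar wR),\label{eq:mass}\\
&\d_tJ+\diver\RE(\overline{\nabla_aw}\otimes\nabla_aw)-\tfrac14\nabla\Delta|w|^2
=-|w|^2\d_ta+J\wedge(\nabla\wedge a)+\RE(\bar R\nabla_aw-\bar w\nabla_aR),\label{eq:mom}\\
&\frac{d}{dt}\,\frac12\|\nabla_aw\|_{L^2}^2=-\int\d_ta\cdot J+2\IM\int\overline{H_aw}\,R .\label{eq:kin}
\end{align}

\begin{definition}
A \emph{density} is a function $0\le\sigma\in C(I;L^1)$ such that $\d_t\sigma+\diver\Phi=h$ for some $|\Phi|\le\sigma$ and $h\in L^1L^1$. We set $[\sigma]=\|\sigma\|_{L^\infty L^1}+\inf\|h\|_{L^1L^1}$.
\end{definition}

Tile $\R^3$ with cubes $Q$ of side $\ell\gtrsim|I|$, and let $\chi_Q\ge 1_Q$ be bump functions adapted to them. Then $\chi_Q\sigma$ is a density with source $\chi_Qh+\nabla\chi_Q\cdot\Phi$. Integrating from a fixed time, we get
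\begin{equation}\label{eq:loc}
\sum_Q[\chi_Q\sigma]\lesssim[\sigma].
\end{equation}

Let $W$ be the space of real fields $B\in C(I;H^1)\cap C^1(I;L^2)$ with finite norm
\[
\|B\|_W=\|(B,\d_tB)\|_{L^\infty(H^1\times L^2)}+\|\Box B\|_{L^1L^2}.
\]
The function $\sigma(B)=\frac12(|\d_tB|^2+|\nabla B|^2+|B|^2)$ is a density with source $\d_tB\cdot(\Box B+B)$. Hence, for $t_0\in I$,
\begin{equation}\label{eq:wave}
[\sigma(B)]\lesssim\|(B,\d_tB)(t_0)\|_{H^1\times L^2}^2+\iint|\d_tB|\,|\Box B| .
\end{equation}
Put $\langle B\rangle^2=\sum_\nu[\sigma(B_\nu)]$. Then $\|(B,\d_tB)\|_{L^\infty(H^1\times L^2)}\lesssim\langle B\rangle\lesssim\|B\|_W$.

The next lemma is a version, for moving weights, of the $L^4_xL^2_t$ estimate that follows from the Stein--Tomas theorem (compare \cite{RV}).

\begin{lemma}\label{lem:free}
Let $\la\ge2$, $\la^{-1}\le\tau\le1$ and $|I|\le\tau$. Let $\tilde P_\la=\chi(|\nabla|/\la)$, where $\chi\in C_c^\infty(1/4,4)$ is real and equals $1$ on $[1/2,2]$. For every density $\sigma$,
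\[
\iint\sigma^{1/2}|e^{it\Delta/2}\tilde P_\la f|^2\lesssim(\tau/\la)^{1/4}\log\la\;[\sigma]^{1/2}\|f\|_{L^2}^2 .
\]
\end{lemma}
\begin{proof}
By Bernstein's inequality we may take $\la$ large. Let $[\sigma]=1$. By $TT^*$ we must bound $\sigma^{1/4}K\sigma^{1/4}$ on $L^2L^2$, where $K$ is space-time convolution with
\begin{equation}\label{eq:ker}
K(t,z)=c\int_\R\frac{e^{ik|z|}}{|z|}\,e^{-itk^2/2}\chi^2(|k|/\la)\,k\,dk .
\end{equation}
Split $K$ smoothly into $O(\log\la)$ pieces $K_\theta$ supported in $\theta/2\le|t|\le2\theta$, where $C\la^{-2}\le\theta\lesssim\tau$ is dyadic and $C$ is large. The first piece also includes all smaller $|t|$. Put $\ell=\max(\theta,\la^{-1})$, so that $\ell\ll\la\theta$ and $\ell^2\lesssim\theta$. We claim that for any cubes $Q,Q'$ of side $\ell$,
\begin{equation}\label{eq:cubes}
\|1_QK_\theta1_{Q'}\|_{L^2L^1\to L^2L^\infty}\lesssim(\la\theta)^{-1}(\la\ell)^{1/2}.
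\end{equation}

Let $d\omega$, with $d\ge0$ and $|\omega|=1$, be the difference of the centers. For the first piece, or if $d\le\la\theta/32$, the kernel is $O(\la^3(\la^2\theta)^{-2})$, trivially or by non-stationary phase. This gives \eqref{eq:cubes}.

Otherwise we can drop the time cutoff, since it is an average of modulations. Write $z=d\omega+\ell\zeta$ with $\zeta\in[-1,1]^3$. Then $|z|^{-1}e^{ik|z|}=d^{-1}e^{ik\omega\cdot z}m(k,\zeta)$, and all $\zeta$-derivatives of $m$ are bounded because $\la\ell^2/d\lesssim1$. So $m=\sum_{n\in\mathbb Z^3}m_n(k)e^{in\cdot\zeta}$ on $[-1,1]^3$, with $\sum\|m_n\|_{L^\infty}\lesssim1$. Up to unimodular factors, the $n$-th term of \eqref{eq:ker} gives the operator $cd^{-1}\mathcal T\,km_n\,\mathcal T^*$, where
\[
\mathcal Tg(t,x)=\int e^{ik\omega\cdot x-itk^2/2}\chi(|k|/\la)g(k)\,dk .
\]
On $Q\times Q$ the kernel of $\mathcal T\mathcal T^*$ is $O(|t|^{-1/2})$, and it is $O(\la(\la^2|t|)^{-2})$ for $|t|\gg\ell/\la$. Hence $\|1_Q\mathcal T\|_{L^2\to L^2L^\infty}^2\lesssim(\ell/\la)^{1/2}$, and likewise for $Q'$. This proves \eqref{eq:cubes}.

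To bound $\sigma^{1/2}K_\theta\sigma^{1/2}$ on $L^2L^2$ we may localize to time intervals of length $O(\theta)$. There $\sum_Q\sup_t\int_Q\sigma\lesssim1$ by \eqref{eq:loc}. Thus Cauchy--Schwarz bounds this operator by the right side of \eqref{eq:cubes}. Also $\|K_\theta\|\lesssim\theta$ by unitarity. The three lines theorem now gives $\|\sigma^{1/4}K_\theta\sigma^{1/4}\|\lesssim(\ell/\la)^{1/4}\lesssim(\tau/\la)^{1/4}$, and we sum over $\theta$.
\end{proof}

\begin{lemma}\label{lem:K}
Let $(i\d_t+\frac12\Delta)u_\la=g$. Assume that $\|u_\la\|_{L^\infty L^2}\le b$, and that $\|u_\la\|^2_{L^2(I\times Q)}\le\ell\la^{-1}b^2$ for every $\ell$ and every cube $Q$ of side $\ell$. Then
\[
\iint\sigma^{1/2}|u_\la|^2\lesssim\la^{-1/12}\log(2\la)\,[\sigma]^{1/2}\big(b^2+\la^{-1}\|g\|_{L^2L^2}^2\big).
\]
\end{lemma}
\begin{proof}
Again let $\la$ be large and $[\sigma]=1$. Put $\tau=\la^{-2/3}$ and $\Gamma=(\tau/\la)^{1/4}\log\la$. If $|I|\le\tau$, the claim follows from Lemma \ref{lem:free} and Duhamel's formula. Otherwise cut $I$ into intervals $I_j$ with lengths in $[\tau/2,\tau]$, and use Duhamel's formula on $I_j$ starting from any $t'\in I_j$. By Lemma \ref{lem:free}, the integral term contributes $O(\Gamma\tau\|g\|^2_{L^2(I_j\times\R^3)})$.

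For the free term, tile space with cubes $Q$ of side $\la\tau=\la^{1/3}$ and let $Q^*=100Q$. For $|t|\le\tau$ and $|x|\ge10\la\tau$, the kernel of $e^{it\Delta/2}\tilde P_\la$ is $O((\la|x|)^{-20})$. Applying Lemma \ref{lem:free} to $\chi_Q\sigma$ and $1_{Q^*}u_\la(t')$, we bound the free contribution by a multiple of
\[
\Gamma\sum_Q[\chi_Q\sigma]^{1/2}\|u_\la(t')\|_{L^2(Q^*)}^2+\la^{-10}b^2 .
\]
Average over $t'\in I_j$ and sum over $j$. By \eqref{eq:loc} and Cauchy--Schwarz, the main term is
\[
\lesssim\Gamma\tau^{-1}\Big(\sum_Q\|u_\la\|^4_{L^2(I\times Q^*)}\Big)^{1/2}\lesssim\Gamma\tau^{-1/2}b^2 .
\]
Finally $\Gamma\tau^{-1/2}=\la\Gamma\tau=\la^{-1/12}\log\la$.
\end{proof}

\section{The linear magnetic Schr\"odinger equation}\label{s:lin}
Fix $M\ge1$. We call $A$ \emph{admissible} on $I$ if $\diver A=0$, $\|A\|_W\le M$ and $|I|\le T_0$, where $T_0=T_0(M)$ is chosen below. Constants may depend on $M$.

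\begin{proposition}\label{prop:lin}
For admissible $A$, the equation $i\d_tu=H_Au$ has a unitary propagator $U_A(t,t')$ on $L^2$. It is uniformly bounded on $H^s$ for $-\delta\le s\le1+\delta$, and strongly continuous for $-\delta\le s\le1$.

For $-\delta\le s\le1$ let $Y^s_A$ be the space of functions
\begin{equation}\label{eq:duh}
u(t)=U_A(t,t_0)f-i\int_{t_0}^tU_A(t,t')F(t')\,dt',\qquad f\in H^s,\quad F\in L^1H^s,
\end{equation}
with norm $\|u\|_{L^\infty H^s}+\|F\|_{L^1H^s}$. For all densities $\sigma$ and all $B\in W$,
\begin{align}
\|\sigma^{1/4}u_\la\|_{L^2L^2}&\lesssim\la^{-s-3\delta}[\sigma]^{1/4}\|u\|_{Y^s_A},\label{eq:smooth}\\
\|Bu_\la\|_{L^2L^2}&\lesssim\la^{-s-1/2+\delta}\langle B\rangle\|u\|_{Y^s_A},\label{eq:Bu}\\
\|u_\la\|_{L^2L^6}&\lesssim\la^{-s+1/4+\delta}\|u\|_{Y^s_A}.\label{eq:str}
\end{align}
Moreover, to each $u\in Y^s_A$ one can attach numbers $c_\la(u)$ with $\|\la^{s-1}c_\la(u)\|_{\ell^2}\lesssim\|u\|_{Y^s_A}$, so that
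\begin{equation}\label{eq:bil}
\|u_\la\|_{L^\infty L^2}\lesssim\la^{-1}c_\la(u),\qquad
\|u_\la v_\mu\|_{L^2L^2}\lesssim\la^{-3/2}c_\la(u)c_\mu(v)\quad(\mu\le\la)
\end{equation}
for all $u\in Y^s_A$ and $v\in Y^{s'}_{A'}$, with $A,A'$ admissible.
\end{proposition}

\begin{proof}
Until Step 6, $A$ has compact spatial Fourier support and $u=U_A(t,t_0)f$ with $f\in H^\infty$. The usual energy method gives $u\in C(I;H^\infty)$. We allow $-\delta\le s\le1+\delta$, and note that
\begin{equation}\label{eq:sum}
\sum_\mu\min(1,\mu/\la)\,\mu^{-s-3\delta}\lesssim\la^{\delta-s}.
\end{equation}
For $\la\ge2$ use an angular partition of unity to write $P_\la=\sum_{k=1}^3P_{\la,k}$, with $|\xi_k|\sim\la$ on the support of $P_{\la,k}$. Put $P_{1,k}=P_1/3$. Let $\sigma_k(t,x_k)$ be the integral of $\sigma$ over the other two space variables. Define
\[
b_\la=\|u_\la\|_{L^\infty L^2}+\la^{1/2}\max_k\sup_{[\sigma]\le1}\|\sigma_k^{1/2}P_{\la,k}u\|_{L^2L^2},\qquad\beta=\sup_\la\la^sb_\la .
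\]
Bernstein's inequality gives $b_\la\lesssim\la\|u_\la\|_{L^\infty L^2}$, so $\beta<\infty$.

\emph{Step 1: products with waves.} On each plane $x_k=\mathrm{const}$, apply the two-dimensional Bernstein inequality to the factor of $B_\nu P_{\mu,k}u$ with lower frequency. Since $\nu^2|B_\nu|^2$ is dominated by an average of translates of $\sigma(B_\nu)$, we get $\|B_\nu u_\mu\|_{L^2L^2}\lesssim\min(1,\mu/\nu)\mu^{-1/2}b_\mu\langle B\rangle$. Summing over $\nu$,
\begin{equation}\label{eq:s1}
\|Bu_\mu\|_{L^2L^2}\lesssim\mu^{-1/2+\delta}b_\mu\langle B\rangle,\qquad
\|B_{>\la/16}u_\mu\|_{L^2L^2}\lesssim\frac\mu\la\,\mu^{-1/2}b_\mu\langle B\rangle\quad(\mu\le\la/16).
\end{equation}

\emph{Step 2: the weighted estimate.} We estimate $P_\la V_Au_\mu$ in $L^2L^2$. If $\mu\le\la/16$, the frequency supports allow the replacements
\begin{equation}\label{eq:repl}
A\cdot\nabla\ \to\ A_{>\la/16}\cdot\nabla,\qquad|A|^2\ \to\ (A+A_{\le\la/16})\cdot A_{>\la/16}.
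\end{equation}
By \eqref{eq:s1} the first order term is then $O(\la^{-1}\mu^{3/2}b_\mu)$. For $\mu>\la/16$ it equals $iP_\la\diver(Au_\mu)$ and is $O(\la\mu^{-1/2+\delta}b_\mu)$. For the quadratic term, use Bernstein's inequality from $L^{3/2}$ and put one potential in $L^\infty L^6$. This gives $O(\la^{1/2}\min(1,\mu/\la)\mu^{-1/2+\delta}b_\mu)$. Therefore
\begin{equation}\label{eq:g}
\|P_\la V_Au\|_{L^2L^2}\lesssim\la^{1/2+\delta-s}\beta .
\end{equation}
The choice $\sigma=\ell^{-3}1_Q$ in the definition of $b_\la$ shows that Lemma \ref{lem:K} applies with $b=3b_\la$. Put
\[
k_\la=\sup_{[\sigma]\le1}\|\sigma^{1/4}u_\la\|_{L^2L^2}+\sup_y\|A\,u_\la(\cdot-y)\|_{L^2L^2}.
\]
Lemma \ref{lem:K}, \eqref{eq:s1} and \eqref{eq:g} give $k_\la\lesssim\la^{-s-30\delta}\beta$. Bernstein's inequality gives $k_\la\lesssim|I|^{1/2}\la^{3/4-s}\beta$. Hence
\begin{equation}\label{eq:k}
k_\la\lesssim|I|^\delta\la^{-s-3\delta}\beta .
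\end{equation}

\emph{Step 3: the balance laws.} Let $\Pi$ be $P_\la$ or $P_{\la,k}$, and put $w=\Pi u$, $a=A_{\le\la}$. Then $\|a\|_{L^\infty L^\infty}\lesssim\la^{1/2}$ and $i\d_tw=H_aw+R$, where
\[
R=i[\Pi,a]\cdot\nabla u+i\Pi(A_{>\la}\cdot\nabla u)+\tfrac12\Pi(|A|^2u)-\tfrac12|a|^2w .
\]
We estimate the contribution of $u_\mu$ to $\sup_y\iint|R|\,|u_\la(\cdot-y)|$.

The commutator vanishes unless $\mu\lesssim\la$. It is bounded pointwise by an average of products of translates of $\la^{-1}|\nabla a|$ and $|\nabla u_\mu|$. Since $|\nabla a|\lesssim\sigma(a)^{1/2}$, it contributes $O((\mu/\la)k_\mu k_\la)$. In the same way $\Pi(A_\nu\cdot\nabla u_\mu)=\Pi\diver(A_\nu u_\mu)$ contributes $O(\nu^{-1}\min(\la,\mu)k_\mu k_\la)$, which we sum over $\nu>\la$. In the quadratic terms we pair one potential with each wave function and use \eqref{eq:s1} and \eqref{eq:repl}. By \eqref{eq:sum} and \eqref{eq:k}, the total is
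\[
\lesssim k_\la\sum_\mu\min(1,\mu/\la)\big(k_\mu+\mu^{-1/2+\delta}b_\mu\big)\lesssim\eta_\la:=|I|^\delta\la^{-2s-2\delta}\beta^2 .
\]
Both $R$ and $w$ have frequency $O(\la)$, and the two force terms in \eqref{eq:mom} have $L^1L^1$ norm $O(\la k_\la^2)$. So the right sides of \eqref{eq:mass} and \eqref{eq:mom} are $O(\eta_\la)$ and $O(\la\eta_\la)$ in $L^1L^1$. In particular
\begin{equation}\label{eq:d}
\|w\|^2_{L^\infty L^2}\lesssim d_\la^2:=\|f_\la\|_{L^2}^2+\eta_\la .
\end{equation}
Write $x=(x_1,x')$ in any orthonormal frame, let $D=\d_1-ia_1$, and set
\[
\varrho=\int|w|^2dx',\qquad j=\int\IM(\bar wDw)\,dx',\qquad\Theta=\int|Dw|^2dx'-\tfrac14\d_1^2\varrho .
\]
We have shown that, in $L^1(I\times\R)$,
\begin{equation}\label{eq:1d}
\d_t\varrho+\d_1j=O(d_\la^2),\qquad\d_tj+\d_1\Theta=O(\la d_\la^2),
\end{equation}
while $\|\varrho\|_{L^\infty L^1}+\la^{-1}\|j\|_{L^\infty L^1}\lesssim d_\la^2$.

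\emph{Step 4: closing the bootstrap.} We claim that $b_\la\lesssim d_\la$. For bounded $\la$ this follows from \eqref{eq:d}. For large $\la$ take, say, $\Pi=P_{\la,1}$ and $[\sigma]\le1$. Let $m=\sigma_1*\omega$, where $\omega(x_1)=\pi^{-1}\eps\la(1+\eps^2\la^2x_1^2)^{-1}$. Uniformly in $0<\eps\le1$,
\[
|\d_1^2m|\lesssim\eps^2\la^2m,\qquad m(t,x_1+y)\lesssim(1+\la^2y^2)\,m(t,x_1).
\]
As $|\xi_1|\sim\la$ on the Fourier support of $w$, the second bound gives $\la^2\int m|w|^2\lesssim\int m|\d_1w|^2$. Fixing $\eps$ small and taking $\la$ large, we obtain
\[
\la^2\int m\varrho\lesssim\int m\,(\Theta-|j|).
\]
The function $\alpha=\int_{-\infty}^{x_1}m$ satisfies $0\le\alpha\le1$ and $|\d_t\alpha|\le m+\|h(t)\|_{L^1}$, where $h$ is the source of $\sigma$. Multiplying the second law in \eqref{eq:1d} by $\alpha$ and integrating gives $\iint m(\Theta-|j|)\lesssim\la d_\la^2$. Frequency localization gives $\varrho\lesssim\omega*\varrho$, so $\la\iint\sigma_1\varrho\lesssim d_\la^2$. This proves the claim.

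It follows that $\beta\lesssim\|f\|_{H^s}+|I|^{\delta/2}\beta$. For $T_0$ small we conclude that $\beta\lesssim\|f\|_{H^s}$ and
\[
\la b_\la\lesssim\la d_\la\lesssim c_\la[f]:=\la\|f_\la\|_{L^2}+\la^{1-s-\delta}\|f\|_{H^s}.
\]
This gives the $H^s$ bound, \eqref{eq:smooth}, \eqref{eq:Bu} and the first part of \eqref{eq:bil}. Estimate \eqref{eq:str} follows from \eqref{eq:g} and \eqref{eq:KT} with $\tau=\la^{-1/2}$.

\emph{Step 5: the bilinear estimate.} Take $w=u_\la$, and let primes denote the objects attached to $w'=v_\mu$, with $\mu\le\la$ and $a'=A'_{\le\mu}$. Differentiate $\iint_{y_1<x_1}\big(j(x_1)\varrho'(y_1)-\varrho(x_1)j'(y_1)\big)$ in time. By \eqref{eq:1d},
\[
\iint(\Theta\varrho'+\varrho\Theta'-2jj')\,dx_1dt\lesssim\la d_\la^2d_\mu'^2 .
\]
After an integration by parts, the left side is the squared $L^2(dt\,dx_1dx'dy')$ norm of
\[
\Xi=Dw(x_1,x')\,\overline{w'(x_1,y')}+w(x_1,x')\,\overline{D'w'(x_1,y')} .
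\]
If $w'=w$, it is at least $\frac12\iint|\d_1\varrho|^2$, because $j^2\le\varrho\int|Dw|^2dx'$. Average over the direction of the $x_1$ axis. Plancherel's formula for the Radon transform gives $\|u_\la\|_{L^4L^4}^4\lesssim\la d_\la^4$. This proves \eqref{eq:bil} when $\mu\sim\la$.

If $\mu\ll\la$, we restrict $\Xi$ to $y'=x'$, at the cost of a factor $\mu$ by Bernstein's inequality in $y'$. Doing so in three directions gives
\[
\|\nabla(w\bar w')-i(a-a')w\bar w'\|_{L^2L^2}\lesssim\mu\la^{1/2}d_\la d'_\mu .
\]
The product $w\bar w'$ has frequency $\sim\la$, and $|a-a'|\lesssim\la^{1/2}$. So the left side is $\gtrsim\la\|w\bar w'\|_{L^2L^2}$, and \eqref{eq:bil} follows.

\emph{Step 6: the general case.} Estimate \eqref{eq:Bu} and Sobolev embedding imply
\begin{equation}\label{eq:HH}
\|(H_A-H_{A'})u\|_{L^2L^2}\lesssim\langle A-A'\rangle\|u\|_{Y^1_{A'}} .
\end{equation}
For admissible $A$, the potentials $A^n=A_{\le2^n}$ are admissible and converge to $A$ in $W$. By \eqref{eq:HH} and unitarity, $U_{A^n}(t,t')f$ is Cauchy in $L^2$ for $f\in H^1$, uniformly in $t,t'$. The uniform $H^{1+\delta}$ bound and density upgrade this to strong convergence on $H^s$, $-\delta\le s\le1$. The limit is $U_A$, and the estimates persist by Fatou's lemma. They extend to \eqref{eq:duh} by Minkowski's inequality, with $c_\la(u)=c_\la[f]+\int c_\la[F(t')]\,dt'$.
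\end{proof}

We record some consequences. If $u\in L^\infty H^1$ and $(i\d_t-H_A)u\in L^1H^s$, then $u\in Y^s_A$: to get \eqref{eq:duh}, pair $u$ with $U_A(\cdot,t)\varphi$ for $\varphi\in H^1$. Estimate \eqref{eq:HH} holds for all admissible potentials. By Bernstein's inequality, \eqref{eq:str} and \eqref{eq:bil},
\begin{equation}\label{eq:inf}
\|u_\la\|_{L^2L^\infty}\lesssim\la^{3/4+\delta-s}\|u\|_{Y^s_A},\qquad\|u_\la\|_{L^4L^r}\lesssim\la^{-3/r}c_\la(u)\quad(4\le r\le\infty).
\end{equation}
Interpolating and summing, we get
\begin{equation}\label{eq:J}
\|u\|_{L^qL^\infty}\lesssim_q\|u\|_{Y^1_A}\quad(q<4),\qquad\|J(u,A)\|_{L^2L^2}\lesssim\|u\|_{Y^1_A}^2 .
\end{equation}
The laws \eqref{eq:mass}--\eqref{eq:kin} hold for every $u\in Y^1_A$. Indeed, if we regularize $A$, $f$ and $F$, the solutions converge in $C(I;H^1)$, the currents converge weakly in $L^2L^2$, and $\nabla_{t,x}A^n$ converges strongly in $L^2L^2$.

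The last result of this section says that concentrated data do not refocus. Let $S_\la\psi(x)=\la^{1/2}\psi(\la x)$, and let $U_0$ be the free propagator.

\begin{lemma}[Extinction]\label{lem:ext}
For every Schwartz function $\psi$, $\|(U_A(t,t')-U_0(t,t'))S_\la\psi\|_{L^6}\to0$ as $\la\to\infty$, uniformly in admissible $A$ and in $t,t'\in I$.
\end{lemma}
\begin{proof}
We may take $A$ smooth and $t'=0$. Put $f=S_\la\psi$ and $u=U_A(t,0)f$. If $|t|\le\la^{-7/4}$, then
\[
\|u-U_0f\|_{L^2}\le|t|\,\|V_AU_0f\|_{L^\infty L^2}\lesssim|t|\,\|f\|_{H^{3/2}}\lesssim\la^{-5/4}.
\]
The $H^{1+\delta}$ norm of this difference is $O(\la^\delta)$, so its $H^1$ norm tends to zero.

For the remaining times, note that $(i\d_t-H_A)\d_ku=i\d_kA\cdot\nabla u+(A\cdot\d_kA)u$. Let $v$ be a homogeneous solution with unit $L^2$ norm. By \eqref{eq:smooth}, \eqref{eq:Bu} and \eqref{eq:inf},
\[
\iint|\nabla A||\nabla u||v|+\|\nabla A\|_{L^\infty L^2}\|u\|_{L^2L^\infty}\|Av\|_{L^2L^2}\lesssim\|f\|_{H^{1-\delta}}\lesssim\la^{-\delta}.
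\]
By duality $\nabla u=U_A\nabla f+O(\la^{-\delta})$ in $L^\infty L^2$. The same holds for $\nabla_Au$, since $\|Au\|_{L^2}\lesssim\|u\|_{H^{1/2}}$. Now $(i\d_t-H_A)(xu)=\nabla_Au$, so Duhamel's formula gives
\[
(x+it\nabla)u(t)=U_A(t,0)(xf)+O(|t|\la^{-\delta})\quad\text{in }L^2 .
\]
Sobolev's inequality for $e^{-i|x|^2/2t}u$ yields $\|u(t)\|_{L^6}\lesssim|t|^{-1}\la^{-2}+\la^{-\delta}$. This tends to zero for $|t|\ge\la^{-7/4}$, and it applies also to $A=0$.
\end{proof}

\section{Local well-posedness}\label{s:lwp}
We first treat the equation with a given admissible potential,
\begin{equation}\label{eq:nls}
i\d_tu=H_Au+\cN(u),\qquad u(t_0)=f.
\end{equation}

\begin{proposition}\label{prop:nls}
Let $1<p\le5$. For every $M$ there are $\tau,K>0$ with the following property. If $A$ is admissible on $I\ni t_0$, $|I|\le\tau$ and $\|f\|_{H^1}\le M$, then \eqref{eq:nls} has a unique solution in $Y^1_A$, and $\|u\|_{Y^1_A}\le K$.
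\end{proposition}

The proof needs three lemmas. Let $\cY$ consist of the finite sums of elements of spaces $Y^1_A$, with possibly different admissible potentials, normed by the infimum of the sums of the norms. Adding the sequences $c_\la$ shows that \eqref{eq:bil} holds in $\cY$. Put
\[
\zeta_\la(u)=\la^{1/5}\|u_\la\|_{L^5L^{10}},\qquad\|u\|_Z^5=\sum_\la\zeta_\la(u)^5 .
\]
The quantity $\|u\|_Z^5$ is an integral in time. Using $\|g\|_{L^{10}}^5\le\|g\|_{L^8}^4\|g\|_{L^\infty}$, \eqref{eq:inf} and Bernstein's inequality, we get
\begin{equation}\label{eq:Z}
\zeta_\la^5\lesssim\min\big\{c_\la^4\la^{-1/2}\|u_\la\|_{L^\infty L^\infty},\ |I|\la^2c_\la^5\big\}\lesssim c_\la^5,\qquad
\|u\|_Z^5\lesssim\|u\|_\cY^4\|u\|_{L^\infty L^6}.
\end{equation}

\begin{lemma}\label{lem:quint}
With any placement of complex conjugates,
\[
\|u^1\cdots u^5\|_{L^1H^1}\lesssim\prod_{i=1}^5\|u^i\|_\cY^{3/4}\|u^i\|_Z^{1/4},\qquad
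\||u|^4z\|_{L^1L^2}\lesssim\|u\|_\cY^3\|u\|_Z\|z\|_{Y^0_A}.
\]
\end{lemma}
\begin{proof}
Relabel the factors so that $\la_1\ge\dots\ge\la_5$. Use \eqref{eq:bil} for the first two and $L^4L^\infty$ for the next two:
\begin{equation}\label{eq:four}
\|u^1_{\la_1}u^2_{\la_2}u^3_{\la_3}u^4_{\la_4}\|_{L^1L^2}\lesssim\la_1^{-3/2}\prod_{i=1}^4c_{\la_i}(u^i).
\end{equation}
Hence $\la_1\|\prod_{i\le5}u^i_{\la_i}\|_{L^1L^2}\lesssim(\la_5/\la_1)^{1/2}\prod c_{\la_i}$. By H\"older's inequality the same quantity is at most $(\la_1/\la_5)^{4/5}\prod\zeta_{\la_i}$. A geometric mean gives
\begin{equation}\label{eq:five}
\la_1\Big\|\prod_{i=1}^5u^i_{\la_i}\Big\|_{L^1L^2}\lesssim(\la_5/\la_1)^{1/8}\prod_{i=1}^5c_{\la_i}(u^i)^{3/4}\zeta_{\la_i}(u^i)^{1/4}.
\end{equation}
We sum by H\"older's inequality in $\ell^5$. For the second estimate, divide by $\la_1$ and use $\la_1^{-1}c_\nu(z)\le\nu^{-1}c_\nu(z)$, which is in $\ell^2$.
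\end{proof}

\begin{lemma}\label{lem:L2}
Let $1<p\le5$. Let $u\in Y^1_A$ and $u'\in Y^1_{A'}$ solve \eqref{eq:nls} with potentials $A$ and $A'$, with norms at most $K$. Then
\[
\|u-u'\|_{Y^0_A}\lesssim_K\|(u-u')(t_0)\|_{L^2}+\|(H_A-H_{A'})u'\|_{L^1L^2}.
\]
\end{lemma}
\begin{proof}
Given $\eps>0$, we can cut $I$ into $C(K,\eps)$ intervals of length at most $\eps$, on each of which
\begin{equation}\label{eq:absorb}
\|(|u|^{p-1}+|u'|^{p-1})z\|_{L^1L^2}\le\eps\|z\|_{Y^0_A}\quad\text{for all }z.
\end{equation}
For $p<5$ this follows from \eqref{eq:J} with $q>p-1$. For $p=5$ it follows from Lemma \ref{lem:quint}, by making the $Z$ norms small. The difference $z=u-u'$ solves $(i\d_t-H_A)z=(H_A-H_{A'})u'+\cN(u)-\cN(u')$. On each interval we absorb the nonlinear difference, and then we iterate.
\end{proof}

\begin{lemma}\label{lem:pert}
Let $p=5$ and $\|\tilde u\|_{Y^1_A}\le K$. There is $\eps_0(M,K)>0$ such that, if
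\[
\|f-\tilde u(t_0)\|_{H^1}+\|(i\d_t-H_A)\tilde u-\cN(\tilde u)\|_{L^1H^1}\le\eps_0,
\]
then \eqref{eq:nls} has a solution on $I$ with $\|u-\tilde u\|_{Y^1_A}\le1$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:quint}, on any subinterval $I'$ and for $z,z'$ in the ball of radius $r\le1$ of $Y^1_A$,
\[
\|\cN(\tilde u+z)-\cN(\tilde u+z')\|_{L^1H^1}\lesssim_K(\|\tilde u\|_Z+r+|I'|)\|z-z'\|_{Y^1_A}.
\]
Cut $I$ into $C(M,K)$ intervals on which $\|\tilde u\|_Z+|I'|$ is small. Solve for $z=u-\tilde u$ by contraction on each of them in turn. The bound for $z$ grows by a fixed factor at each step.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nls}]
Uniqueness follows from Lemma \ref{lem:L2}. If $p<5$, choose $\max(2,p-1)<q<4$. Then
\[
\|N(u)\|_{L^1H^1}\lesssim|I|^{1-(p-1)/q}\|u\|^{p-1}_{L^qL^\infty}\|u\|_{L^\infty H^1},
\]
and differences satisfy the analogous bound in $L^1L^2$. By \eqref{eq:J}, for small $\tau$ the Duhamel map is a contraction on a ball of $L^\infty H^1\cap L^qL^\infty$ with the $L^\infty L^2$ metric.

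From now on $p=5$. Lemma \ref{lem:pert} with $\tilde u=U_A(\cdot,t_0)f$ gives a solution on a short interval depending on $A$ and $f$. It can be continued as long as its $Y^1_A$ norm stays bounded, because then \eqref{eq:duh} has limits in $H^1$ at the endpoints. Let
\[
\mathcal L_A(f)=\int|f|^2+\frac12|\nabla_Af|^2+\frac12|\nabla\phi|^2+\frac13|f|^6 ,\qquad \phi=(-\Delta)^{-1}|f|^2.
\]
Then $\|f\|_{H^1}^2\lesssim\mathcal L_A(f)$, and along a solution
\begin{equation}\label{eq:work}
\frac d{dt}\mathcal L_{A(t)}(u(t))=-\int\d_tA\cdot J .
\end{equation}
Indeed, by \eqref{eq:kin} it suffices to know that the potential energy has derivative $2\RE\langle\cN(u),\d_tu\rangle$. We have $u\in C^1(I;H^{-1})$ and $\phi u\in C(I;H^1)$, which settles the Hartree part. By convexity, the increment of the power part lies between the pairings of $2(u(t+h)-u(t))$ with $N(u(t))$ and with $N(u(t+h))$, and $N(u)\in L^1H^1$. The same proof gives \eqref{eq:work} for $p<5$, with the corresponding potential energy.

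Let $\mathcal P(E)$ be the conclusion of the proposition, with $\tau,K$ depending on $M$ and $E$, for all data such that $\mathcal L_{A(t_0)}(f)\le E$. It holds for small $E$, by Lemma \ref{lem:pert} with $\tilde u=0$. Suppose that $E_c=\sup\{E:\mathcal P(E)\text{ holds}\}$ is finite.

\emph{Step 1: a concentrating profile.} The $Y^1_A$ norm depends continuously on the interval. So the failure of $\mathcal P(E_c+1/n)$ gives admissible $A^n$ and solutions $u^n$ on intervals $I_n$ with
\[
|I_n|\le n^{-6},\qquad\|u^n\|_{Y^1_{A^n}}=n,\qquad\sup_{I_n}\mathcal L_{A^n}(u^n)\le E_c+o(1).
\]
The last bound uses \eqref{eq:work} and \eqref{eq:J}. In particular $u^n$ is bounded in $L^\infty H^1$. Choose a subinterval on which $\|\cN(u^n)\|_{L^1H^1}=1$. There the $Y^1_{A^n}$ norm is bounded, so $\|u^n\|_Z\gtrsim1$ by Lemma \ref{lem:quint}. By \eqref{eq:Z} there are $\la_n\ge|I_n|^{-1/4}$ and a space-time point, which we translate to the origin, with $|P_{\la_n}u^n(0,0)|\gtrsim\la_n^{1/2}$.

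Write $S_n=S_{\la_n}$. Along a subsequence, $S_n^{-1}u^n(0)$ converges weakly in $\dot H^1$ and almost everywhere to some $\psi\ne0$. Choose $\psi^n\in C_c^\infty$ converging to $\psi$ in $\dot H^1$ so slowly that $S_n\psi^n\to0$ in $L^2$, hence in $L^r$ for $2\le r<6$. Put $r^n=u^n(0)-S_n\psi^n$. The term $S_n\psi^n$ contributes $o(1)$ to the charge, to the Hartree energy and to all terms containing $A^n$. Weak convergence and the Brezis--Lieb lemma give
\[
\mathcal L_{A^n(0)}(r^n)=\mathcal L_{A^n(0)}(u^n(0))-\int\Big(\frac12|\nabla\psi|^2+\frac13|\psi|^6\Big)+o(1).
\]
By the definition of $E_c$, for large $n$ the solutions $w^n$ of \eqref{eq:nls} with $w^n(0)=r^n$ exist on $I_n$ and are bounded in $Y^1_{A^n}$.

\emph{Step 2: $w^n$ vanishes at the scale of the profile.} Let $\tilde w^n(t)=S_n^{-1}w^n(\la_n^{-2}t)$ on $\tilde I_n=\la_n^2I_n$, extended continuously by constants in time. We may assume that $\tilde I_n$ converges to an interval $I_\infty\ni0$, possibly degenerate or unbounded. The rescaled magnetic potentials are $O(\la_n^{-1/2})$ in $L^\infty L^6$, and the electric ones are uniformly $O(\la_n^{-2})$. So $\tilde w^n$ is bounded in $L^\infty\dot H^1$ and $\d_t\tilde w^n$ in $L^\infty H^{-1}_{loc}$. A subsequence converges in $C_{loc}(\R;L^2_{loc})$ to some $w$ with $w(0)=0$, which on $I_\infty$ solves
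\begin{equation}\label{eq:flat}
(i\d_t+\tfrac12\Delta)w=|w|^4w .
\end{equation}
By Fatou's lemma, $y(t)=\|N(w)\|_{L^1([0,t];\dot H^1)}$ is finite. The Strichartz and Sobolev inequalities give $y\lesssim\|\nabla w\|^5_{L^5L^{30/11}}\lesssim y^5$. By continuity $y=0$, and so $w=0$.

\emph{Step 3: evolution of the profile.} By \cite{CKSTT2}, for every $\psi\in\dot H^1(\R^3)$ equation \eqref{eq:flat} has a global solution $v$ with $v(0)=\psi$, and all Strichartz norms of $\nabla v$ on $\R$ are finite. In particular $N(v)\in L^1(\R;\dot H^1)$.

Fix $\eps>0$. Approximate $\psi$ in $\dot H^1$ and $N(v)$ in $L^1\dot H^1$, within $\eps$, by $\psi'$ and $F$ whose spatial Fourier transforms are smooth and compactly supported (in $t$ as well) away from $\xi=0$. Let $(i\d_t+\frac12\Delta)v'=F$, $v'(0)=\psi'$. By Strichartz estimates, $v'\in L^5(\R;L^{10})$ and $\|N(v')-F\|_{L^1\dot H^1}\lesssim\eps$. On $I_n$ define
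\[
V^n(t)=S_nv'(\la_n^2t),\qquad F^n(t)=\la_n^2S_nF(\la_n^2t),
\]
and let $v^n$ solve $(i\d_t-H_{A^n})v^n=F^n$, $v^n(0)=S_n\psi'$. For large $n$, the norms of $V^n$ in $Y^1_0$ and of $v^n$ in $Y^1_{A^n}$ are bounded independently of $\eps$. Lemma \ref{lem:ext} and dominated convergence in \eqref{eq:duh} give $v^n-V^n\to0$ in $L^\infty L^6$, hence in $Z$. By Lemma \ref{lem:quint}, we may replace $v^n$ by $V^n$ in any quintic expression in $v^n,w^n$, with an error $o(1)$ in $L^1H^1$. In particular $\|N(v^n)-F^n\|_{L^1H^1}\lesssim\eps+o(1)$.

\emph{Step 4: decoupling.} We claim that $N(V^n+w^n)-N(V^n)-N(w^n)\to0$ in $L^1H^1$. Each term contains a factor $V^n$, which has frequency $\sim_\eps\la_n$, and a factor $w^n$. By \eqref{eq:five}, the dyadic terms with $\la_1/\la_5\ge L$ contribute $O(L^{-1/16})$, uniformly in $n$. The number of remaining terms is bounded independently of $n$. After rescaling, each is bounded by a constant times
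\[
\|\dot Pv'\cdot\dot P'\tilde w^n\|_{L^{5/2}(\tilde I_n;L^5)},
\]
where $\dot P,\dot P'$ are fixed homogeneous dyadic projections. The second factor is bounded in $L^5(\tilde I_n;L^{10})$ and in $L^\infty L^\infty$, and it tends to zero pointwise by Step 2. The first is a fixed element of $L^5L^{10}$, which we can approximate by bounded functions with compact support. So this norm tends to zero. Letting $L\to\infty$ proves the claim.

The Hartree terms are $O(|I_n|)$ in $L^1H^1$. Thus $\tilde u=v^n+w^n$ has $Y^1_{A^n}$ norm bounded independently of $\eps$, and the quantity in Lemma \ref{lem:pert}, with $f=u^n(0)$, is $O(\eps)+o(1)$. Taking $\eps$ small and then $n$ large, we find that $\|u^n\|_{Y^1_{A^n}}$ is bounded. This is a contradiction, so $E_c=\infty$.
\end{proof}

We call a solution of \eqref{eq:ms} \emph{strong} if, locally in time, $A\in W$ and $u\in Y^1_A$.

\begin{proposition}\label{prop:lwp}
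Every datum in $X_E$ has a unique strong solution on an interval $[-\tau,\tau]$. The time $\tau$ and the norms in $W$ and $Y^1_A$ are controlled by the $X_E$ norm of the datum. On bounded sets of $X_E$, the flow is Lipschitz for the norm of $L^2\times H^1\times L^2$, uniformly on that interval.
\end{proposition}
\begin{proof}
Let $M$ be a large multiple of one plus the norm of the datum. Given an admissible $A$, let $u$ solve \eqref{eq:nls} with datum $u_0$, and let $\Box\tilde A=\PP J(u,A)$ with datum $(A_0,A_1)$. By \eqref{eq:J}, $\|\tilde A\|_W\le M/2+C|I|^{1/2}K^2\le M$ for small $\tau$.

Consider a second triple $(A',u',\tilde A')$, whose datum is at distance $\varkappa$ in $L^2\times H^1\times L^2$. Put $z=u-u'$, $B=A-A'$ and $\tilde B=\tilde A-\tilde A'$. Lemma \ref{lem:L2} and \eqref{eq:HH} give $\|z\|_{Y^0_A}\lesssim\varkappa+|I|^{1/2}\langle B\rangle$. Since $\PP\nabla=0$,
\[
\Box\tilde B=\PP\IM\big(\bar z\nabla(u+u')\big)-\PP G,\qquad G=B|u|^2+A'(|u|^2-|u'|^2).
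\]
By \eqref{eq:Bu} for $A'z$ and the $L^2L^\infty$ bounds for $u,u'$, we have $\|G\|_{L^1L^2}\lesssim|I|\langle B\rangle+\|z\|_{Y^0_A}$. For $\nu\ge2$ the operator $P_\nu\PP$ is an average of translations. So \eqref{eq:smooth} with $\sigma=\sigma(\tilde B_\nu)$ gives
\[
\iint|\d_t\tilde B_\nu|\,\big|P_\nu\PP\big(\bar z\nabla(u+u')\big)\big|\lesssim[\sigma]^{1/2}\|z\|_{Y^0_A}\sum_{\max(\la,\mu)\gtrsim\nu}(\la\mu)^{-3\delta}\lesssim\nu^{-3\delta}[\sigma]^{1/2}\|z\|_{Y^0_A}.
\]
For $\nu=1$ the same bound follows from Bernstein's inequality. Insert these estimates in \eqref{eq:wave} and sum over $\nu$:
\[
\|z\|_{Y^0_A}+\langle\tilde B\rangle\lesssim_{M,K}\varkappa+|I|^{1/2}\langle B\rangle .
\]
For small $\tau$, the iterates of $A\mapsto\tilde A$, started from the free wave, therefore converge geometrically in $C(I;L^2\times H^1\times L^2)$. The currents stay bounded in $L^2L^2$, the wave functions in $L^\infty H^1$, and the nonlinearities in $L^1H^1$. These bounds pass to the limit, which is thus a strong solution. Applied to two strong solutions, the same inequality gives uniqueness and the Lipschitz bound.
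\end{proof}

The next statement, proved in the Appendix, removes the auxiliary spaces from the uniqueness class.

\begin{proposition}\label{prop:uu}
Let $(u,A,\d_tA)\in L^\infty(I;X_E)$ solve \eqref{eq:ms}. If $\gamma=3$, assume also that $u\in C(I;H^1)$. Then the solution is strong.
\end{proposition}

\section{Global existence}\label{s:glob}
\begin{proof}[Proof of Theorem \ref{th:1}]
A strong solution conserves charge by \eqref{eq:mass}. Its wave energy has derivative $\int\d_tA\cdot J$, so $\mathcal E$ is conserved by \eqref{eq:work}. These quantities bound $\|u\|_{H^1}$ and $\|\nabla_{t,x}A\|_{L^2}$, and $\|A\|_{L^2}$ grows at most linearly. Hence Proposition \ref{prop:lwp} can be iterated over any bounded interval with a fixed step. The space-time bounds come from \eqref{eq:J} and the definition of $Y^1_A$. Uniqueness comes from Proposition \ref{prop:uu}.

If the data converge in $X_E$, then the solutions converge in $C([-T,T];L^2\times H^1\times L^2)$, and their energies converge. Let $t_n\to t$. Each term of the energy is weakly lower semicontinuous, so each term at time $t_n$ converges to its value at $(u,A)(t)$. Thus $\nabla_{A^n}u^n(t_n)\to\nabla_Au(t)$ strongly in $L^2$, and $u^n(t_n)\to u(t)$ in $H^1$. This is uniform convergence in $X_E$.
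\end{proof}

\begin{proof}[Proof of Theorem \ref{th:2}]
It suffices to work on one interval $I=[0,\tau]$ of Proposition \ref{prop:lwp}. Constants now depend on the $X$ norm of the datum.

\emph{Step 1: the potential.} By \eqref{eq:str} and interpolation, $\|u_\la\|_{L^{8/3}L^4}\lesssim\la^{-4/5}$. Since $\PP\nabla=0$, in each dyadic term of $\PP(\bar u\nabla u)$ we may put the derivative on the lower frequency. Hence
\[
\|\PP(\bar u\nabla u)\|_{L^1H^{1/2}}\lesssim\sum_{\mu\le\la}\la^{1/2-4/5}\mu^{1/5}\lesssim1 .
\]
Also $\|A|u|^2\|_{H^{1/2}}\lesssim\|A|u|^2\|_{W^{1,3/2}}\lesssim\|u\|_{L^\infty}$, which is integrable in time. So $(A,\d_tA)$ is bounded in $C(I;H^{3/2}\times H^{1/2})$, and $\d_tA$ in $C(I;L^3)$.

\emph{Step 2: an elliptic bound.} Suppose that $u\in H^1$ and $H_Au+N(u)=G\in L^2$. Test with $v=\min(|u|,k)^{p-1}u$. Since $\RE\langle\nabla_Av,\nabla_Au\rangle\ge0$, we get $\|v\|_{L^2}\le\|G\|_{L^2}$, and then $\|N(u)\|_{L^2}\le\|G\|_{L^2}$. The operator $V_A$ maps $H^{3/2}$ to $L^2$, so $H_A$ is self-adjoint on $H^2$. For solutions of \eqref{eq:nls} this gives
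\begin{equation}\label{eq:ell}
\|u(t)\|_{H^2}\lesssim1+\|\d_tu(t)\|_{L^2}.
\end{equation}

\emph{Step 3: the $H^2$ bound.} Following Kato \cite{K}, we differentiate in time. Let $u^n$ solve \eqref{eq:nls} with potential $A^n=A_{\le2^n}$ and datum $u_0$. By Lemma \ref{lem:L2} and \eqref{eq:HH}, $u^n\to u$ in $L^\infty L^2$. The function $z=u^n-u_0$ satisfies
\[
(i\d_t-H_{A^n})z=H_{A^n}u_0+\cN(u^n),\qquad|N(u^n)|\lesssim|u^n|^{p-1}|z|+|u_0|^p .
\]
So \eqref{eq:absorb} gives $\|z(h)\|_{L^2}\lesssim h$ for small $h>0$. Lemma \ref{lem:L2}, applied to $u^n(\cdot+h)$ and $u^n$, yields
\[
\|u^n(t+h)-u^n(t)\|_{L^2}\lesssim h+\int_0^t\|(H_{A^n(t'+h)}-H_{A^n(t')})u^n(t')\|_{L^2}\,dt' .
\]
The integrand is $O_n(h)$, so $u^n\in L^\infty H^2$ by \eqref{eq:ell}. It is then also $O(h\|u^n(t')\|_{H^2})$ uniformly in $n$, by the $L^3$ bound on $\d_tA$. Letting $h\to0$ and using \eqref{eq:ell} and Gronwall's lemma, we bound $u^n$ in $L^\infty H^2$. The same bound holds for $u$, and $u\in C(I;H^{7/4})$ by interpolation.

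\emph{Step 4: continuity.} The real-linear differential $\cN'(u)$ is a bounded operator on $L^2$, and it depends continuously on $u\in H^{7/4}$. Taking weak limits in Duhamel's formula for the difference quotients, we obtain
\begin{equation}\label{eq:ut}
\d_tu(t)=-iU_A(t,0)\big(H_{A_0}u_0+\cN(u_0)\big)-i\int_0^tU_A(t,t')\big(i\d_tA\cdot\nabla_Au+\cN'(u)\d_tu\big)\,dt' .
\end{equation}
Thus $\d_tu\in C(I;L^2)$, and the equation gives $u\in C(I;H^2)$.

Finally, let $(u^n,A^n)$ now denote solutions of \eqref{eq:ms} whose data converge in $X$. By Theorem \ref{th:1} and the uniform bounds, $u^n\to u$ in $C(I;H^{7/4})$. The currents converge in $C(I;L^2)$ and are bounded in $L^\infty H^1$. So $(A^n,\d_tA^n)$ converges in $C(I;H^{3/2}\times H^{1/2})$. The equation gives $\|u^n-u\|_{H^2}\lesssim\|\d_t(u^n-u)\|_{L^2}+o(1)$. By \eqref{eq:HH}, $U_{A^n}\to U_A$ strongly on $L^2$, uniformly in both times. Subtracting the formulas \eqref{eq:ut}, we get
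\[
\|\d_t(u^n-u)(t)\|_{L^2}\le o(1)+C\int_0^t\|\d_t(u^n-u)\|_{L^2}\,dt' ,
\]
and Gronwall's lemma concludes the proof.
\end{proof}

\section{Quantum Magnetohydrodynamics}\label{s:qmhd}
In terms of $\sqrt\rho$ and $\Lambda$, with $J=\sqrt\rho\,\Lambda$ and $P(\rho)=\frac{\gamma-1}\gamma\rho^\gamma$, the QMHD system reads
\begin{equation}\label{eq:qmhd}
\left\{\begin{aligned}
&\d_t\rho+\diver J=0,\\
&\d_tJ+\diver(\Lambda\otimes\Lambda+\nabla\sqrt\rho\otimes\nabla\sqrt\rho)+\nabla P(\rho)=\rho E+J\wedge B+\tfrac14\nabla\Delta\rho,\\
&\diver E=\rho,\quad\diver B=0,\quad\nabla\wedge E=-\d_tB,\quad\nabla\wedge B=J+\d_tE .
\end{aligned}\right.
\end{equation}
Given $(u,A)$, put $\sqrt\rho=|u|$, $E=-\d_tA-\nabla\phi$ and $B=\nabla\wedge A$. Let $\Lambda=J/|u|$ where $u\ne0$, and $\Lambda=0$ elsewhere.

\begin{proposition}
Let $1<\gamma\le3$. For every datum in $X_E$, the solution of Theorem \ref{th:1} defines a global weak solution of \eqref{eq:qmhd}. The Lorentz force $\rho E+J\wedge B$ belongs to $L^2_{loc}(\R;L^1(\R^3))$, and the energy
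\[
\int\frac12|\nabla\sqrt\rho|^2+\frac12|\Lambda|^2+\frac1\gamma\rho^\gamma+\frac12|E|^2+\frac12|B|^2\,dx
\]
is conserved.
\end{proposition}
\begin{proof}
We have $\rho,E,B\in L^\infty L^2$ and $J\in L^2_{loc}L^2$, which gives the bound on the force. The polar factorization lemma \cite[Lemma 5.3]{ADM} states that, for $u\in H^1$ and $A\in L^3$,
\[
\RE(\overline{\nabla_Au}\otimes\nabla_Au)=\nabla\sqrt\rho\otimes\nabla\sqrt\rho+\Lambda\otimes\Lambda\quad\text{a.e.}
\]
So the hydrodynamic energy equals $\mathcal E$. As noted in Section \ref{s:lin}, \eqref{eq:mass} and \eqref{eq:mom} hold with $w=u$, $a=A$ and $R=\cN(u)$. For almost every $t$ we have $u(t)\in H^1\cap L^\infty$, and the last term of \eqref{eq:mom} equals $-\rho\nabla\phi-\nabla P(\rho)$. This gives the first two equations. Maxwell's equations follow from $\Box A=\PP J$ and $\nabla\d_t\phi=J-\PP J$. The initial values are attained because the solution is continuous in $X_E$.
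\end{proof}

\section{Appendix - Unconditional uniqueness}
We prove Proposition \ref{prop:uu}. The first step follows the a priori estimates of \cite{NW,AMS1}. The recursion that comes after it is in the spirit of Dodson's long time Strichartz estimates \cite{D}. Constants may depend on the solution.

\emph{Step 1: the potential is in $W$.} We first show that, for $0<\alpha\le1/2$,
\begin{equation}\label{eq:imp}
\|A_\nu\|_{L^2L^\infty}\lesssim\nu^\alpha\ \text{ for all }\nu\quad\Longrightarrow\quad\|u_\la\|_{L^2L^6}\lesssim\la^{-(1-\alpha)/2}\ \text{ for all }\la .
\end{equation}
The hypothesis gives $\|P_\la(V_Au+\phi u)\|_{L^2L^2}\lesssim\la^\alpha$. Indeed, $|A|^2u+\phi u\in L^\infty L^2$, and for $\nu\gg\la$ the term $P_\la\diver(A_\nu u)$ is $O(\la\nu^{\alpha-1})$.

Let $v=u(\cdot+y)-u$. As $k\to\infty$, $|u|^{p-1}1_{|u|>k}\to0$ in $L^\infty L^{3/2}$. This follows from Chebyshev's inequality if $p<5$, and from the compactness of $u(I)$ in $L^6$ if $p=5$. So for any $\eps>0$ we can write $N(u(\cdot+y))-N(u)=G+g$, with $\|G\|_{L^{6/5}}\le\eps\|v\|_{L^6}$ and $\|g\|_{L^2}\le C_\eps|y|$. Apply \eqref{eq:KT} to $v_\la$ with $\tau=\la^{-1-\alpha}$, and sum with the Littlewood--Paley inequalities in $L^6$ and $L^{6/5}$:
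\[
\|v\|_{L^2L^6}^2\lesssim\sum_\la\min(1,\la|y|)^2\la^{\alpha-1}+C_\eps^2|y|^2+\eps^2\|v\|_{L^2L^6}^2 .
\]
The last term is finite and can be absorbed. Thus $\|v\|_{L^2L^6}\lesssim|y|^{(1-\alpha)/2}$, which proves \eqref{eq:imp}.

Interpolating the conclusion of \eqref{eq:imp} with the energy bound gives $\|u_\la\|_{L^{2/\theta}L^r}\lesssim\la^{-1+\theta(1+\alpha)/2}$, where $1/r=1/2-\theta/3$. Moving the derivative to the lower frequency, we see that
\[
\PP(\bar u\nabla u)\in L^{1/\theta}L^{r/2}\qquad\text{if }\ 0<\theta(1+\alpha)<1 .
\]
Also $A|u|^2\in L^\infty L^2$. If $\Box A\in L^1H^{-\alpha'}$ with $\alpha'\ge0$, the non-endpoint wave Strichartz estimates \cite{GV} and Bernstein's inequality give the hypothesis of \eqref{eq:imp} for every $\alpha>\alpha'$.

We start from $\alpha=1/2$, which holds by Bernstein's inequality. With $\theta=3/5$ and $L^{5/3}\subset H^{-3/10}$ we reach $\alpha=5/16$. Then $\theta=3/4$ gives $\Box A\in L^1L^2$. Hence $A\in W$, and \eqref{eq:imp} applies for every small $\alpha>0$. Interpolation with $L^\infty L^6$ and Bernstein's inequality give
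\begin{equation}\label{eq:start}
\|u_{\le\la}\|^4_{L^4L^r}\lesssim_\alpha\la^{1+\alpha-12/r}\qquad(12\le r\le\infty,\ \alpha>0).
\end{equation}
After shortening $I$, the potential $A$ is admissible. It remains to show that $N(u)\in L^1H^1$.

\emph{Step 2: a partition of $I$.} For $s\in\{0,-\delta\}$ put
\[
\mathcal K_s(\la)=1+\|N(u_{\le\la})\|_{L^1H^1}+\la^{1-s}\|N(u)-N(u_{\le\la})\|_{L^1H^s}.
\]
If this is finite, cut $I$ into $O(\mathcal K_s(\la))$ intervals on each of which the same expression is at most $2$. On each of them, $u$ is the sum of a function of size $O(1)$ in $Y^1_A$ and a function of size $O(\la^{s-1})$ in $Y^s_A$. So \eqref{eq:bil} and \eqref{eq:four} hold there, with
\begin{equation}\label{eq:part}
\sum_{\mu\le\la}c_\mu^2\lesssim1 .
\end{equation}
In particular $\|u_\la\|_{L^4L^\infty}^4\lesssim\mathcal K_s(\la)$ on the whole of $I$. Below we write $N^{(\mu)}=N(u_{\le\mu})-N(u_{\le\mu/2})$, with $u_{\le1/2}=0$.

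\emph{Step 3: the case $p<5$.} Suppose that $\|u_{\le\la}\|^4_{L^4L^\infty}\lesssim\la^\theta$, with $0<\theta'=\theta(p-1)/4<1$. By \eqref{eq:start} this holds for $\theta$ slightly above $1$. Then $\|N(u_{\le\la})\|_{L^1H^1}\lesssim\la^{\theta'}$ and $\|N^{(\mu)}\|_{L^1L^2}\lesssim\mu^{\theta'-1}$. Thus $\mathcal K_0(\la)\lesssim\la^{\theta'}$, and Step 2 replaces $\theta$ by $\theta'$.

By iteration, $\theta$ can be taken arbitrarily small. Hence $N(u)\in L^1H^s$ and $u\in Y^s_A$ for all $0\le s<1$. By \eqref{eq:inf}, $u\in L^qL^\infty$ for all $q<4$, and so $N(u)\in L^1H^1$.

\emph{Step 4: the case $p=5$.} Let $1/r=1/2+\delta/3$, so that $L^r\subset H^{-\delta}$. Put
\[
y_\mu=\mu^{1+\delta}\|N^{(\mu)}\|_{L^1L^r},\qquad\Sigma(\la)=\sum_{\mu\le\la}y_\mu .
\]
H\"older's inequality and \eqref{eq:start} in $L^4L^{12/\delta}$ give $\Sigma(\la)\lesssim\la^{1+\delta/2}$. Since $N^{(\mu)}$ has frequency $O(\mu)$, we have $\|N^{(\mu)}\|_{L^1H^1}\lesssim y_\mu$. Therefore
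\[
\mathcal K_{-\delta}(\la)\lesssim1+\sum_{\mu\ge\la}(\la/\mu)^{1+\delta}\Sigma(\mu)\lesssim1+\Sigma^*(\la),\qquad
\Sigma^*(\la):=\sup_{\mu\ge\la}(\la/\mu)^{1+\delta/2}\Sigma(\mu)<\infty .
\]
Let $\eps_\nu=\nu\|u_\nu\|_{L^\infty L^2}$. It tends to zero because $u\in C(I;H^1)$. On an interval of the partition, use \eqref{eq:four} and put the lowest frequency in $L^\infty L^{3/\delta}$. The contribution of that interval to $\sum_{\mu_0<\mu\le\la}y_\mu$ is
\[
\lesssim\sum_{\substack{\la\ge\la_1\ge\dots\ge\la_5\\ \la_1>\mu_0}}(\la_5/\la_1)^{1/2-\delta}c_{\la_1}c_{\la_2}c_{\la_3}c_{\la_4}\eps_{\la_5}
\lesssim\sup_{\la_1>\mu_0,\ \la_5\le\la_1}(\la_5/\la_1)^{1/4}\eps_{\la_5},
\]
by \eqref{eq:part}. The right side tends to zero as $\mu_0\to\infty$. Sum over the partition and fix $\mu_0$ large. This gives $\Sigma(\la)\le C+\frac12\Sigma^*(\la)$ for all $\la$, and hence $\Sigma^*(\la)\le C+\frac12\Sigma^*(\la)$. So $\Sigma$ is bounded, and $N(u)\in L^1H^1$. \qed

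\end{document}
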